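\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
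\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{The Genus Problem over Rational Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any field of characteristic not two. The \emph{genus} of a division algebra is the set of division algebras with the same maximal subfields. Can a quaternion algebra over $F(x)$ have non-trivial genus? We prove that it cannot, even though the genus over $F$ itself may be infinite. More generally, an anisotropic $d$-fold Pfister form over a rational function field in $2^{d-2}$ variables is determined by its $(d-1)$-fold divisors. In contrast, in every degree $n\geq 3$ we construct division algebras of infinite genus over a field of the form $F(x)$. We also prove the conjecture of Chernousov, Rapinchuk and Rapinchuk on killing the genus of a simple algebraic group by a purely transcendental extension.
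\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation and context}
The \emph{genus} $\gen(D)$ of a central division algebra $D$ over a field $K$ is the set of classes of central division $K$-algebras with the same degree and the same maximal subfields as $D$. It is called \emph{trivial} if it has one element. G. Prasad and A. Rapinchuk asked whether the genus of a quaternion algebra is trivial \cite[Remark 5.4]{PR}; see \cite{CRR15} for a survey. This holds over global fields. It fails over certain fields obtained as infinite towers of function fields \cite[Section 2]{GS}, and over such fields the genus can be infinite \cite{Meyer,Tik16}.

Rational function fields have been the main testing ground for positive results. S. Garibaldi and D. Saltman proved that quaternion algebras over $F(x_1,\dots,x_n)$ have trivial genus when $F$ is what they call transparent, for instance local or global \cite{GS}. The stability theorem of A. Rapinchuk and I. Rapinchuk says that if all quaternion division algebras over $F$ have trivial genus, then so do those over $F(x)$ \cite{RR}; see also \cite{CRR13,KM}. These arguments show that two algebras in one genus differ by a constant class, and then use the hypothesis on $F$ to show that this class is zero. They leave the following question open; see the introduction of \cite{Tik26}.

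\begin{question}\label{Q1}
Is there a field $F$ of characteristic not two and a quaternion division algebra over $F(x)$ with non-trivial genus?
\end{question}

For an absolutely almost simple $K$-group $G$, the genus $\gen_K(G)$ is the set of inner forms of $G$ with the same isomorphism classes of maximal tori. V. Chernousov, A. Rapinchuk and I. Rapinchuk found that the genus can shrink when variables are adjoined to the base field. They conjectured that the next question has a positive answer when $k$ is finitely generated, of characteristic prime to the order of the Weyl group \cite[Conjecture 1.7]{CRR}. They treated the groups $\operatorname{SL}_{1}(A)$ and the groups of type $G_2$ \cite[Theorems 1.5 and 1.6]{CRR}.

\begin{question}\label{Q2}
Let $G$ be an absolutely almost simple group over $k$. Is there an integer $m$, depending only on the type of $G$, with the following property? For $K=k(x_1,\dots,x_m)$, every member of $\gen_K(G_K)$ comes from a $k$-group $H$ such that $H_F\in\gen_F(G_F)$ for all field extensions $k\subset F$.
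\end{question}

Both questions concern reduction of structure to maximal tori. We approach them by the method D. Ofek used for reduction of structure to parabolic subgroups \cite{Ofek}. To show that a reduction always exists, he tests it on one versal object \cite[Lemma 3.5]{Ofek}. To show that it need not exist, he imposes relations between Brauer classes generically and checks that the relevant invariants survive \cite[Theorem 7.2]{Ofek}.

\subsection{Main results}
Our first theorem answers Question~\ref{Q1}.

\begin{theorem}\label{quaternion theorem}
Let $F$ be a field with $\Char(F)\neq 2$. Two quaternion division algebras over $F(x)$ with the same maximal subfields are isomorphic.
\end{theorem}

This is the case $d=2$ of the following result, which we prove in Section~\ref{main section}.

\begin{theorem}\label{Pfister theorem}
Let $F$ be a field with $\Char(F)\neq 2$, let $d\geq 2$ and put $r=2^{d-2}$. Two anisotropic $d$-fold Pfister forms over $F(x_1,\dots,x_r)$ with the same $(d-1)$-fold Pfister divisors are isometric.
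\end{theorem}

Since $F$ is arbitrary, the same holds with more than $r$ variables. For $d=3$ the theorem says that an octonion division algebra over $F(x,y)$ is determined by its quaternion subalgebras. The closest earlier result is \cite[Theorem 9.1]{GS}, which assumes the vanishing of an unramified cohomology group.

If the two forms are defined over $F$, one can spend the $r$ variables on a generic divisor of one of them. In general the forms depend on these variables, and none are left to spend. We write down the generic divisor anyway, near one point of affine space. We then show that a Chern number modulo two prevents it from dividing both forms.

In Section~\ref{killing section} we answer Question~\ref{Q2} for all types, which proves \cite[Conjecture 1.7]{CRR}.

\begin{theorem}\label{killing theorem}
Let $G$ be an absolutely almost simple group over a finitely generated field $k$ with $\Char(k)\neq2$. Let $m$ be the number of roots of $G$ and put $K=k(x_1,\dots,x_m)$. Then every member of $\gen_K(G_K)$ is of the form $H_K$, where $H$ is a $k$-group such that $H_F\in\gen_F(G_F)$ for every field extension $k\subset F$.
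\end{theorem}

Finally, in Section~\ref{higher degree section} we show that Theorem~\ref{quaternion theorem} is special to degree two. In higher degrees even finiteness fails.

\begin{theorem}\label{higher degree theorem}
For every $n\geq3$ there is a field $F$ containing $\bC$ and infinitely many pairwise non-isomorphic central division $F$-algebras of degree $n$ that have the same splitting fields of transcendence degree at most one over $F$. In particular, there is a division algebra of degree $n$ over $F(x)$ with infinite genus.
\end{theorem}

D. Krashen and M. Lieblich obtained such families for finite splitting fields and function fields of curves of genus at most one \cite{KL}. Theorem~\ref{higher degree theorem} allows all curves.

\subsection{Notational conventions}
We write $\pf{a_1,\dots,a_d}=\bigotimes_i\langle 1,-a_i\rangle$. A \emph{divisor} of a $d$-fold Pfister form $\pi$ is a $(d-1)$-fold Pfister form $\rho$ such that $\pi\cong\rho\otimes\pf{b}$ for some $b$. A \emph{slot} of $\pi$ is an element $a_1$ such that $\pi\cong\pf{a_1,\dots,a_d}$ for some $a_2,\dots,a_d$. We put $H^d(K)=H^d(K,\bZ/2)$ and denote by $e(\pi)=(a_1)\cup\dots\cup(a_d)$ the symbol of $\pi$. The symbol determines $\pi$ up to isometry by \cite{Voevodsky,OVV}; for $d=2$ this is classical.

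For a field $\Phi$ we write $\Phi_r=\Phi((t_1))\cdots((t_r))$. Brauer groups are written additively. Statements from \cite{CRR,GS,Ofek} are numbered as in the arXiv versions.

\subsection{Acknowledgements}
Besides \cite{Ofek}, we use several ideas from other authors. Counting zero-cycles modulo points of even degree is familiar from Rost's degree formula and Vishik's isotropic Chow groups. The tower in Section~\ref{higher degree section} follows the pattern of Merkurjev's constructions and of the examples in \cite{GS,KL,Meyer,Tik16}. Lemma~\ref{order of omega} is a variant of Lichtenbaum's period-index relations for curves \cite{Lichtenbaum}.

\section{A theorem of Garibaldi and Saltman}
In this section we recall why two Pfister forms with the same divisors differ by a constant. Throughout, $\pi$ and $\pi'$ are anisotropic $d$-fold Pfister forms over a field $K$, with $d\geq2$, that have the same divisors. They then have the same slots.

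\begin{lemma}\label{lifting slots}
Let $\cO\subset K$ be a local subring in which $2$ is invertible, and suppose $\pi=\pf{a_1,\dots,a_d}$ with $a_i\in\cO^*$. If the reduction of $\pi$ is hyperbolic, then $\pi$ and $\pi'$ have a common slot $a\in\cO^*$ with residue $1$.
\end{lemma}
\begin{proof}
The pure part of the reduction is isotropic, so it represents $-1$. Lifting a vector, we see that the pure part of $\pi$ represents $-a$ for some $a$ with residue $1$. By the pure subform theorem \cite[Theorem X.1.5]{Lam}, $a$ is a slot of $\pi$.
\end{proof}

The next statement is a consequence of \cite[Proposition 8.1]{GS}. We include the short proof.

\begin{theorem}\label{constant difference}
If $K=F(x_1,\dots,x_r)$ and $\Char(F)\neq 2$, then $e(\pi)+e(\pi')$ comes from $H^d(F)$.
\end{theorem}
\begin{proof}
A class in $H^d(K)$ that is unramified at all discrete valuations trivial on $F$ is constant \cite[Part I, Theorem 10.1]{GMS}. Let $v$ be such a valuation. We show that the two symbols have the same residue. By symmetry we may assume that $e(\pi)$ is ramified. Then $\pi=\pf{a_1,\dots,a_{d-1},b}$, where the $a_i$ are units and $v(b)=1$. By assumption $\pi'\cong\pf{a_1,\dots,a_{d-1},b'}$ for some $b'$. If $v(b')$ is odd we are done.

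Otherwise we may take $b'$ to be a unit. Since $b$ is a slot of $\pi'$, this form is hyperbolic over $K_v(\sqrt b)$, which has the same residue field as $K_v$. So the reduction of $\pi'$ is hyperbolic. By Lemma~\ref{lifting slots} applied to $\pi'$, some slot of $\pi$ is a square in $K_v$. This is impossible because $e(\pi)$ is ramified.
\end{proof}

\section{Preliminaries}
Let $F$ be a field with $\Char(F)\neq2$. We denote by $\Phi$ the subfield of an algebraic closure $\overline F$ fixed by a Sylow $2$-subgroup of $\operatorname{Aut}(\overline F/F)$. It is perfect, it is a union of odd degree extensions of $F$, and all of its proper finite extensions have even degree.

A field whose absolute Galois group is a pro-$2$-group is large \cite[Introduction]{CT}, and so is a complete discretely valued field. A large field $k$ is existentially closed in $k((t))$ \cite[Proposition 1.1]{Pop}. Hence a $\Phi$-variety with a $\Phi_r$-point has a $\Phi$-point.

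\begin{lemma}\label{anisotropy lemma}
Let $\pi,\pi'$ be non-isometric anisotropic $d$-fold Pfister forms over $K=F(x_1,\dots,x_r)$ with the same divisors. Then $\pi$ and $\pi'$ remain anisotropic under every $F$-embedding $K\to\Phi_r$.
\end{lemma}
\begin{proof}
By Theorem~\ref{constant difference}, $\beta=e(\pi)+e(\pi')$ is a non-zero element of $H^d(F)$. Write $\pi=\pf{a_1,\dots,a_d}$ and let $U\subset\bA^r_F$ be the open set on which the $a_i$ are units. Suppose $\pi$ is isotropic over $\Phi_r$. Then the quadric bundle over $U$ defined by $\pi$ has a $\Phi_r$-point, and so it has a $\Phi$-point. Its image is a closed point $P\in U$ of odd degree. By Springer's theorem on odd degree extensions, the reduction of $\pi$ at $P$ is isotropic, and therefore hyperbolic.

By Lemma~\ref{lifting slots}, both forms are hyperbolic over the fraction field of $\widehat\cO_{U,P}$. So $\beta$ vanishes over that field. Since $\widehat\cO_{U,P}$ is a complete regular local ring, $\beta$ vanishes over its residue field $F(P)$. This contradicts the fact that $[F(P):F]$ is odd. The same argument applies to $\pi'$.
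\end{proof}

We will use the following case of Gabber's theorem \cite[Expos\'e X, Theorem 2.1]{Gabber}. In characteristic zero it follows from resolution of singularities. For $r=1$, which suffices for Theorem~\ref{quaternion theorem}, one can take $X=\bP^1_\Phi$.

\begin{theorem}[Gabber]\label{alteration}
Let $Z\subsetneq\bP^r_\Phi$ be a closed subset. There is a smooth projective integral $\Phi$-variety $X$ and a surjective generically finite morphism $f:X\to\bP^r_\Phi$ of odd degree such that $f^{-1}(Z)$ is a divisor with strict normal crossings.
\end{theorem}

We end with an observation that will be used three times. Let $X$ be a projective variety over a field and let $U\subset X$ be an open subset containing all closed points of odd degree. By the localization sequence, the degree modulo two factors as
\begin{equation}\label{degree mod 2}
\CH_0(X)\longrightarrow\CH_0(U)\longrightarrow\bZ/2.
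\end{equation}

\section{Definite forms and their Chern numbers}\label{definite section}
In this section $X$ is a smooth projective integral variety of dimension $r$ over $\Phi$, and $\Delta\subset X$ is a divisor with strict normal crossings. A non-zero rational function is called \emph{monomial} if its divisor is supported on $\Delta$. A matrix is called monomial if its non-zero entries are.

At a point $P\in X(\Phi)$ we always choose regular parameters $t_1,\dots,t_r$ that include local equations of the components of $\Delta$. A monomial function then has the form $\varepsilon\prod_it_i^{m_i}$ with $\varepsilon\in\cO_{X,P}^*$. We call a diagonal form $\varphi=\langle a_1,\dots,a_n\rangle$ with monomial entries \emph{definite} if the following conditions hold at every $P\in X(\Phi)$:
\begin{enumerate}
\item $a_j=\varepsilon_j\prod_it_i^{2m_{ij}}$ for some units $\varepsilon_j$ and integers $m_{ij}$.
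\item The form $\langle\varepsilon_1(P),\dots,\varepsilon_n(P)\rangle$ is anisotropic over $\Phi$.
\end{enumerate}
For a monomial function $a$ and a definite form $\varphi$ we put
$$D(a)=\Big\lfloor\tfrac12\Div(a)\Big\rfloor,\qquad \Lambda(\varphi)=\bigoplus_{j=1}^n\cO_X(D(a_j))\subset\Phi(X)^n.$$
At a rational point $P$, the form $\varphi$ is unimodular on $\Lambda(\varphi)_P$ and its reduction is anisotropic.

\begin{lemma}\label{integrality}
Let $j:\varphi\to\psi$ be an isometric embedding of definite forms given by a monomial matrix. Then $j(\Lambda(\varphi)_P)\subset\Lambda(\psi)_P$ for all $P\in X(\Phi)$.
\end{lemma}
\begin{proof}
Rescale the standard bases by products of powers of the $t_i$ to get bases of the two lattices. Let $w$ be the image of a basis vector of $\Lambda(\varphi)_P$. Then $\psi(w)$ is a unit at $P$, and near $P$ the coordinates $w_l$ of $w$ can only have poles along the divisors $t_i=0$.

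The ring $\cO_{X,P}/(t_i)$ is regular and $\psi$ is anisotropic over its residue field. So $\psi$ is anisotropic over its fraction field. It follows that $2\min_l\ord_{t_i}(w_l)=\ord_{t_i}\psi(w)=0$. Thus $w$ has no poles at $P$.
\end{proof}

The next proposition is the main tool of this paper. Under a definiteness hypothesis, it gives an invariant shared by all maximal common subforms of two forms. We compare two such subforms through a generic pencil of linear maps.

\begin{proposition}\label{parity}
Let $\rho,\tilde\rho,\sigma,\sigma'$ be diagonal forms with $\dim\rho=\dim\tilde\rho$ such that
$$\tilde\rho,\qquad \rho\perp\sigma,\qquad\rho\perp\sigma',\qquad\sigma\perp-\sigma'$$
are definite. Assume $\tilde\rho$ embeds isometrically in both $\rho\perp\sigma$ and $\rho\perp\sigma'$ by monomial matrices. Then
$$\deg c_r(\Lambda(\tilde\rho))\equiv\deg c_r(\Lambda(\rho))\pmod 2.$$
\end{proposition}
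\begin{proof}
Write the two embeddings as $(A,B)$ and $(A',B')$, where $A,A'$ are the components in $\rho$. Put $S=A-A'$ and $T=A+A'$. Let $b_\rho$ be the symmetric bilinear form with $b_\rho(w,w)=\rho(w)$. For every vector $v$ we have
\begin{equation}\label{key identity}
b_\rho(Sv,Tv)=\rho(Av)-\rho(A'v)=\sigma'(B'v)-\sigma(Bv).
\end{equation}
Let $t$ be a new variable. We claim that the rational map of vector bundles
$$S-tT:\Lambda(\tilde\rho)\dashrightarrow\Lambda(\rho)$$
on $X_{\Phi((t))}$ is regular and invertible at every closed point $Q$ of odd degree. The proposition then follows from \eqref{degree mod 2}, since Chern numbers do not change under extension of the base field.

The residue field $M$ of $Q$ is a complete discretely valued field of odd degree over $\Phi((t))$. So its residue field is $\Phi$, and $t$ has odd valuation in $M$. Since $X$ is projective, $Q$ extends to a morphism $\Spec\cO_M\to X$. The closed point is sent to some $P\in X(\Phi)$. By Lemma~\ref{integrality} the maps $A,A',B,B'$ are regular at $P$, and hence at $Q$.

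Pull all lattices and maps back to $\cO_M$. The forms $\rho$, $\tilde\rho$ and $\sigma\perp-\sigma'$ are unimodular with anisotropic reduction. Therefore they are anisotropic over $M$ and their non-zero values have even valuation. Suppose $Sv=tTv$ for a vector $v$ over $M$. By \eqref{key identity},
$$t\,\rho(Tv)=\sigma'(B'v)-\sigma(Bv).$$
Comparing the parities of the valuations, we see that both sides vanish. Hence $Tv=0$ and $Bv=0$. Then $Sv=0$ and $Av=\frac12(S+T)v=0$. So $\tilde\rho(v)=\rho(Av)+\sigma(Bv)=0$, and $v=0$. The two bundles have the same rank, so the claim follows.
\end{proof}

\section{Pfister forms with the same divisors}\label{main section}
In this section we prove Theorem~\ref{Pfister theorem}. Put $K=F(x_1,\dots,x_r)$ with $r=2^{d-2}$. We assume that $\pi,\pi'$ are non-isometric anisotropic $d$-fold Pfister forms over $K$ with the same divisors, and derive a contradiction. By Theorem~\ref{constant difference},
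$$0\neq\beta=e(\pi)+e(\pi')\in H^d(F).$$
In particular $F$ is infinite. Specializing the two symbols at a rational point shows that $\beta$ is a sum of symbols over $F$. So $F^*$ contains a non-square $\lambda$, which remains a non-square in $\Phi$.

\subsection{Two divisors}
Write $\pi=\tau\otimes\pf{b,c}$ with $\tau=\pf{a_1,\dots,a_{d-2}}$. For $d=2$ this means $\tau=\langle1\rangle$. We have $\tau=\langle g_1,\dots,g_r\rangle$, where the $g_j$ are the products $\prod_{i\in I}(-a_i)$ over all subsets $I\subset\{1,\dots,d-2\}$. After a translation of the coordinates we may assume that $b,c$ and the $a_i$ are units at the origin. Define
$$h_j=\frac{b}{cg_j},\qquad s_j=1-\lambda h_j^2,\qquad y_j=s_jx_j,\qquad u=b+c\sum_{j=1}^rg_jy_j^2 .$$
The functions $s_j$ and $u$ are units at the origin. Put
$$\rho=\tau\otimes\pf{c},\qquad\tilde\rho=\tau\otimes\pf{u}.$$
Clearly $\pi\cong\rho\otimes\pf{b}$. Since $-u$ is represented by $\tau\otimes\langle-b,-c,bc\rangle$, the form $\tilde\rho$ divides $\pi$ as well \cite[Theorem X.1.10]{Lam}. By assumption both forms divide $\pi'$. Write $\pi'\cong\rho\otimes\pf{b'}$ and put $\sigma=-b\rho$ and $\sigma'=-b'\rho$. Then
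$$\pi\cong\rho\perp\sigma,\qquad\pi'\cong\rho\perp\sigma'.$$
Fix isometric embeddings of $\tilde\rho$ in $\rho\perp\sigma$ and in $\rho\perp\sigma'$.

By Theorem~\ref{alteration} we can choose $f:X\to\bP^r_\Phi$ of odd degree and $\Delta\subset X$ such that the functions $a_i,b,b',c,u,y_j$ and the matrices of the two embeddings are monomial on $X$.

\begin{lemma}\label{forms are definite}
The forms $\tilde\rho$, $\rho\perp\sigma$, $\rho\perp\sigma'$ and $\sigma\perp-\sigma'$ are definite on $X$.
\end{lemma}
\begin{proof}
Let $P\in X(\Phi)$ and identify $\widehat\cO_{X,P}$ with $\Phi[[t_1,\dots,t_r]]$. This gives an $F$-embedding $K\to\Phi_r$. Let $a=\varepsilon\prod t_i^{m_i}$ be one of the functions $a_i,b,b',c,u$. It is a slot of $\pi$ or $\pi'$.

Suppose some $m_i$ is odd. Compose the embedding with the substitution
$$t_i\mapsto\varepsilon(P)t_i^2,\qquad t_l\mapsto t_l^2\quad(l\neq i),$$
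which is an injective endomorphism of $\Phi[[t_1,\dots,t_r]]$. Under the resulting embedding $K\to\Phi_r$ the slot $a$ becomes a square. This contradicts Lemma~\ref{anisotropy lemma}. So all the $m_i$ are even, and the four forms satisfy condition (1) of the definition.

Given (1), condition (2) says that the forms are anisotropic over $\Phi_r$. For the first three this follows from Lemma~\ref{anisotropy lemma}. The form $\sigma\perp-\sigma'$ is similar to the Pfister form $\rho\otimes\pf{bb'}$, whose symbol is $\beta$. The class $\beta$ is non-zero over $\Phi$, and hence over $\Phi_r$.
\end{proof}

Proposition~\ref{parity} now gives
\begin{equation}\label{same parity}
\deg c_r(\Lambda(\rho))+\deg c_r(\Lambda(\tilde\rho))\equiv0\pmod2 .
\end{equation}

\subsection{The Chern numbers}
We will show that the left side of \eqref{same parity} is odd. Consider the rank $r$ vector bundle
$$E=\bigoplus_{j=1}^r\cO_X\big(D(cg_j)-D(u)\big).$$

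\begin{lemma}\label{additive polynomial}
We have $\deg c_r(\Lambda(\rho))+\deg c_r(\Lambda(\tilde\rho))\equiv\deg c_r(E)\pmod 2$.
\end{lemma}
\begin{proof}
Let $U$ be the complement of those components of $\Delta$ along which one of $a_i,c,u$ has odd order. It contains $X(\Phi)$ by Lemma~\ref{forms are definite}. So by \eqref{degree mod 2} we may compute in $\CH^*(U)/2$. On $U$ the map $a\mapsto D(a)$ is additive on the group generated by $-1$ and these functions.

The polynomial
$$p(z)=\prod_{I\subset\{1,\dots,d-2\}}\Big(z+\sum_{i\in I}\xi_i\Big)\in\bF_2[\xi_1,\dots,\xi_{d-2}][z]$$
is additive in $z$, because its roots form an $\bF_2$-vector space. Substitute $\xi_i=D(a_i)$. The total Chern class of $\Lambda(\rho)$ is
$$p(1)\,p(1+D(c))=p(1)^2+p(1)\,p(D(c))=p(1)^2+p(D(c)).$$
The last equality holds because $p(D(c))$ has codimension $r=\dim X$. In the same way, the total Chern class of $\Lambda(\tilde\rho)$ is $p(1)^2+p(D(u))$. The sum of the two classes is $p(D(c)-D(u))=c_r(E)$.
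\end{proof}

\begin{lemma}\label{odd Chern number}
The integer $\deg c_r(E)$ is odd.
\end{lemma}
\begin{proof}
The vector $(1,y_1,\dots,y_r)$ defines an isometric embedding
$$\langle u\rangle\longrightarrow\langle b,cg_1,\dots,cg_r\rangle.$$
Both forms are definite, since their negatives are diagonal subforms of $\tilde\rho$ and $\rho\perp\sigma$ respectively. By Lemma~\ref{integrality}, the rational section $y=(y_1,\dots,y_r)$ of $E$ is regular at every point of $X(\Phi)$.

Suppose $y$ vanishes at $P\in X(\Phi)$. We claim that $f(P)$ is the origin. Let $\nu$ be the valuation on $\Phi(X)$ induced by the embedding in $\Phi_r$ attached to $P$. It is centered at $P$ and has residue field $\Phi$. The vanishing of $y$ means that $\nu(cg_jy_j^2)>\nu(u)$ for all $j$. Hence $\nu(u)=\nu(b)$, and
\begin{equation}\label{valuation inequality}
2\nu(x_j)+2\nu(s_j)-\nu(h_j)>0\qquad\text{for all }j.
\end{equation}
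Since $\lambda$ is not a square in $\Phi$, we have $\nu(s_j)=\min(0,2\nu(h_j))$. So $2\nu(s_j)-\nu(h_j)\leq0$ for either sign of $\nu(h_j)$. By \eqref{valuation inequality}, $\nu(x_j)>0$ for all $j$. This proves the claim.

Let $V\subset\bA^r_\Phi$ be a neighborhood of the origin on which $c,u,g_j,s_j$ are units. Over $f^{-1}(V)$ the bundle $E$ is trivial and $y$ is the pullback of $(s_1x_1,\dots,s_rx_r)$. The zero scheme of this section on $V$ is the reduced origin.

Let $Z$ be the set of points outside $f^{-1}(0)$ at which $y$ has a pole or vanishes. It does not meet $f^{-1}(V)$, so it is closed. We have shown that it has no rational points. On $X\setminus Z$ the class $c_r(E)$ is represented by the localized top Chern class of $y$, which is a zero-cycle class on $f^{-1}(0)$. Localized Chern classes commute with proper pushforward \cite[Proposition 14.1]{Fulton}, so this class has degree $\deg(f)$. Since $\deg(f)$ is odd, the lemma follows from \eqref{degree mod 2}.
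\end{proof}

\begin{proof}[Proof of Theorems~\ref{Pfister theorem} and~\ref{quaternion theorem}]
Lemmas~\ref{additive polynomial} and~\ref{odd Chern number} contradict \eqref{same parity}. This proves Theorem~\ref{Pfister theorem}.

A quaternion division algebra $D$ is determined by its norm form, which is an anisotropic $2$-fold Pfister form. The divisors of this form are the forms $\pf{a}$ such that $K(\sqrt a)$ is a maximal subfield of $D$. So Theorem~\ref{quaternion theorem} is the case $d=2$.
\end{proof}

\begin{remark}
For $d=2$ the invariant is elementary. If $K(\sqrt a)$ is the function field of a smooth geometrically connected curve of genus $g$ and $\pf{a}$ is definite on $\bP^1_\Phi$, then $\deg D(a)\equiv g+1\pmod 2$. The proof shows that in a non-trivial genus all these curves would have genera of the same parity, and then produces two slots of different parity.

For $d=2$ the number of variables in Theorem~\ref{Pfister theorem} cannot be lowered, by \cite[Section 2]{GS}. We do not know whether $2^{d-2}$ is optimal for $d\geq3$.
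\end{remark}

\section{Killing the genus of a simple group}\label{killing section}
In this section we prove Theorem~\ref{killing theorem} by testing on the generic maximal torus. A reduction of structure to a parabolic subgroup specializes because flag varieties are projective. The variety of embeddings of a torus is not projective, so we need a substitute. Over perfect fields the next lemma follows from a theorem of M. Florence \cite{Florence}. For finitely generated residue fields, compare \cite[Theorem 1.1]{CRR}.

We use the theorem of Nisnevich and Guo: if $\mathcal H$ is a reductive group scheme over a discrete valuation ring $R$, then $H^1(R,\mathcal H)\to H^1(\operatorname{Frac}R,\mathcal H)$ is injective (\cite{Guo}; see also \cite[Theorem 2.4]{CRR}).

\begin{lemma}\label{specializing tori}
Let $H$ be a connected reductive group and $T$ a torus over a field $F$. If $T_{F((t))}$ is isomorphic to a maximal torus of $H_{F((t))}$, then $T$ is isomorphic to a maximal torus of $H$.
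\end{lemma}
\begin{proof}
Let $S\subset H$ be a maximal $F$-torus with normalizer $N$. Choose a finite Galois extension $F\subset E$ that splits $S$ and $T$, and put $\Gamma=\Gal(E/F)$. Split maximal tori are conjugate, so the given torus is $gSg^{-1}$ for some $g\in H(E((t)))$. It is the twist of $S$ by the cocycle $z_\gamma=g^{-1}\gamma(g)\in N(E((t)))$.

Sending a cocharacter $\chi$ to $\chi(t)$ gives a $\Gamma$-equivariant decomposition
$$N(E((t)))=X_*(S)\rtimes N(E[[t]]).$$
Write $z_\gamma=\chi_\gamma(t)n_\gamma$. Then $n$ is a cocycle, and $\chi_{\gamma\delta}=\chi_\gamma+n_\gamma\gamma(\chi_\delta)$. Put $\mu=\sum_\delta\chi_\delta$. Summing over $\delta$ gives $|\Gamma|\chi_\gamma=\mu-n_\gamma\gamma(\mu)$. Thus after the substitution $t=s^{|\Gamma|}$ we have
$$z_\gamma=\mu(s)\,n_\gamma\,\gamma(\mu(s))^{-1}.$$

So the class of $n$ in $H^1(F[[s]],H)$ is trivial over $F((s))$, and therefore it is trivial. Reducing modulo $s$, we get $\overline n_\gamma=h^{-1}\gamma(h)$ for some $h\in H(E)$. Then $hSh^{-1}$ is a maximal $F$-torus of $H$. The cocycles $\overline n$ and $z$ have the same image in the Weyl group, so this torus is isomorphic to $T$.
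\end{proof}

The following proposition holds over any field.

\begin{proposition}\label{generic torus}
Let $G,H$ be connected reductive groups over a field $k$, each with $m$ roots, and put $K=k(x_1,\dots,x_m)$. If $G_K$ and $H_K$ have the same isomorphism classes of maximal tori, then so do $G_F$ and $H_F$ for every field extension $k\subset F$.
\end{proposition}
\begin{proof}
The variety $Y$ of maximal tori of $G$ is smooth of dimension $m$. It is $k$-rational by a theorem of Chevalley and Grothendieck \cite[Expos\'e XIV, Th\'eor\`eme 6.1]{SGA3}. Identify $k(Y)$ with $K$ and let $\mathcal T\to Y$ be the tautological torus. By assumption $\mathcal T_K$ is isomorphic to a maximal torus of $H_K$.

A maximal torus $T\subset G_F$ is a point of $Y(F)$. The completed local ring of $Y_F$ at this point is $F[[t_1,\dots,t_m]]$. This gives a $k$-embedding of $K$ in $L=F((t_1))\cdots((t_m))$. A torus over a complete local ring is determined by its closed fiber, so $\mathcal T_L\cong T_L$. Thus $T_L$ is isomorphic to a maximal torus of $H_L$. Applying Lemma~\ref{specializing tori} $m$ times, we find that $T$ is isomorphic to a maximal torus of $H_F$. The same argument applies with $G$ and $H$ interchanged.
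\end{proof}

\begin{proof}[Proof of Theorem~\ref{killing theorem}]
For a finitely generated field $k$ of characteristic not two, every member of $\gen_{k(x)}(G_{k(x)})$ comes from a member of $\gen_k(G)$ \cite[Theorem 1.3]{CRR}. Applying this $m$ times shows that every member of $\gen_K(G_K)$ has the form $H_K$ for an inner form $H$ of $G$. Now apply Proposition~\ref{generic torus}.
\end{proof}

\section{Division algebras of degree at least three}\label{higher degree section}
In this section we prove Theorem~\ref{higher degree theorem}. All fields have characteristic zero. The plan is to force a curve to split a given Brauer class by imposing a relation on its Jacobian generically.

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $L$, with Picard scheme $\Pic_C$ and Jacobian $J$. For a smooth $L$-variety $S$ the Leray spectral sequence gives an exact sequence
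\begin{equation}\label{Leray}
\Pic(C\times S)\longrightarrow\Pic_C(S)\stackrel{\delta}{\longrightarrow}\Br(S)\longrightarrow\Br(C\times S).
\end{equation}
In particular, $\delta(\Pic_C(L))$ is the group of classes split by $L(C)$. We denote by $\omega_C\in\Br(J)$ the image under $\delta$ of the inclusion $J\to\Pic_C$. Then $\delta(z)=\omega_C(z)$ for every point $z$ of $J$, and $\omega_C(0)=0$.

\begin{lemma}\label{order of omega}
Let $\ell$ be a prime. If $L(C)$ splits a class in $\Br(L)$ whose order is a power of $\ell$ greater than $2$, then $\ell$ divides the order of $\omega_C$.
\end{lemma}
\begin{proof}
Suppose the order $q$ of $\omega_C$ is prime to $\ell$. Let $m$ be the least positive degree of an element of $\Pic_C(L)$. We first show that $m$ divides $2q$.

By \eqref{Leray}, multiplication by $q$ on $J$ is induced by a line bundle $\mathcal Q$ on $C\times J$. The bundle $\mathcal Q\otimes(1\times[-1])^*\mathcal Q^{-1}$ induces multiplication by $2q$, and it is algebraically trivial on the fibers of $C\times J\to C$. So it defines an $L$-morphism $\phi:C\to\Pic^0_J\cong J$. With the appropriate sign for the last isomorphism, $\phi(P)-\phi(Q)=2q[P-Q]$ for all geometric points $P,Q$. Hence $2q[P]-\phi(P)$ does not depend on $P$. It is an element of $\Pic_C(L)$ of degree $2q$.

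Let $\delta_\ell$ be the $\ell$-primary component of $\delta$ on $\Pic_C(L)$. It vanishes on $J(L)$, so it factors through the degree. Its image is therefore generated by $\gamma=\delta_\ell(M)$, where $\deg M=m$. The canonical class comes from a line bundle on $C$. Moreover $\delta(M)$ is killed by $\chi(M)$, because the cohomology groups of $M$ are $\delta(M)$-twisted vector spaces. This gives
$$\frac{2g-2}{m}\,\gamma=0,\qquad(m+1-g)\gamma=0.$$

If $m$ is odd, these relations imply $2m\gamma=0$, and $m$ divides $q$. If $m$ is even, the first relation implies $(g-1)\gamma=0$, and so $m\gamma=0$. In both cases $2q\gamma=0$. Hence $2\gamma=0$, contrary to the hypothesis.
\end{proof}

Let $F$ be a field. We call a pair $(L,C)$ \emph{admissible} if $L$ is a finite extension of $F$, $C$ is a curve over $L$ as above, and $\ell$ divides $[L:F]\cdot\ord(\omega_C)$.

\begin{lemma}\label{one step}
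Let $(L,C)$ be admissible and let $\beta\in\Br(F)$ be killed by $\ell$. There is a smooth geometrically integral $F$-variety $W$ such that:
\begin{enumerate}
\item $\beta$ is split by the function field of $C$ over $L\otimes_FF(W)$.
\item $W$ has a point over every field extension of $F$ that splits $\beta$.
\item The map $\Br(F)\to\Br(F(W))$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be a Severi-Brauer scheme with class $\omega_C-\beta$ over an open neighborhood of the origin of $J$. Put $W=R_{L/F}(Y)$. Over $L\otimes_FF(W)$ the variety $Y$ has a point. Its image $z$ in $J$ satisfies $\delta(z)=\beta$, which proves (1). The fiber of $Y$ over the origin has class $-\beta$, which proves (2).

Put $A=R_{L/F}(J)$. Let $\eta\in\Br(A)$ be the corestriction of the pullback of $\omega_C$ along the canonical map $A_L\to J$. We have $\eta(0)=0$. The decomposition $L\otimes_FL=L\times L'$ gives $A_L=J\times A'$, and $\eta_L$ restricts to $\omega_C$ on $J\times\{0\}$.

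The generic fiber of $W\to A$ is the Weil restriction of a Severi-Brauer variety. The Galois invariants of its geometric Picard group are generated by $\cO(1,\dots,1)$. So the kernel of $\Br(F(A))\to\Br(F(W))$ is generated by the corestriction $\eta-[L:F]\beta$; see \cite[Corollary 2.12]{MT}.

Suppose $\gamma\in\Br(F)$ vanishes over $F(W)$. Since $\Br(A)$ embeds in $\Br(F(A))$, we have $\gamma=j(\eta-[L:F]\beta)$ in $\Br(A)$ for some integer $j$. Evaluating at the origin gives $\gamma=-j[L:F]\beta$. Hence $j\eta=0$, and so $j\omega_C=0$. By admissibility $\ell$ divides $j[L:F]$. Therefore $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher degree theorem}]
Since $n\geq3$, there is a prime $\ell$ such that the $\ell$-part of $n$ is greater than $2$. Over $F_0=\bC(a,b,s,t_1,t_2,\dots)$ consider the symbol classes
$$\alpha=(a,b)_n,\qquad\beta_i=(s,t_i)_\ell,\qquad\alpha_i=\alpha+\beta_i\qquad(i\geq1).$$
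The $\alpha_i$ are pairwise distinct. Over $F_0(s^{1/\ell})$ they are all equal to $\alpha$, which has order $n$ there.

We construct regular extensions $F_0\subset F_1\subset\cdots$. Given $F_h$, well-order the isomorphism classes of triples $(L,C,i)$ with $(L,C)$ admissible over $F_h$. Go through them by transfinite induction, taking unions at limit stages. At each successor stage extend scalars in the next triple to the current field. If the pair is still admissible, pass to the function field given by Lemma~\ref{one step} for $\beta_i$. Otherwise do nothing. Let $F_{h+1}$ be the resulting field and put $F=\bigcup_hF_h$.

By Lemma~\ref{one step}(3), the $\alpha_i$ are pairwise distinct over $F$. By Lemma~\ref{one step}(2), each variety in the construction has a rational point once $s^{1/\ell}$ is adjoined. So $\Br(F_0(s^{1/\ell}))\to\Br(F(s^{1/\ell}))$ is injective. Hence $\alpha$ and all the $\alpha_i$ have order $n$ over $F$. In particular $\alpha_F$ has index $n$.

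An admissible pair $(L,C)$ over $F$ is defined over some $F_h$. It is admissible over every field between $F_h$ and $F$, because the order of $\omega_C$ over a larger field divides its order over a smaller one. By construction, $L(C)$ therefore splits all the $\beta_j$.

Now let $M$ be an extension of $F$ of transcendence degree at most one that splits $\alpha$ or one of the $\alpha_i$. We claim that $M$ splits all the $\beta_j$. We may assume that $M$ is finitely generated over $F$. After adjoining a variable if $M$ is finite over $F$, we may write $M=L(C)$. If $\ell$ divides $[L:F]$, then $(L,C)$ is admissible. If it does not, the $\ell$-primary part of the class split by $M$ still has order greater than $2$ over $L$. Then $(L,C)$ is admissible by Lemma~\ref{order of omega}. This proves the claim.

It follows that $\alpha$ and all the $\alpha_i$ have the same splitting fields of transcendence degree at most one. In particular they have the same finite splitting fields, so they all have index $n$. The corresponding division algebras remain division and pairwise non-isomorphic over $F(x)$. There they have the same finite splitting fields, and hence the same maximal subfields.
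\end{proof}

\end{document}
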